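# Optimal Product-State Approximations for High-Degree Local Hamiltonians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Product-state approximation theorems bound the energy that is lost when entanglement is ignored. For 2-local Hamiltonians of degree $D$ on sites of dimension $d$, Brandão and Harrow (STOC '13) bounded the loss per term by $O((d^2\log d/D)^{1/3})$. We prove that the correct exponent is $1/2$, for every locality $k$. If the average site lies in $D$ terms and no two sites share more than $\Delta$ terms, the loss is $O_{k,d}(\sqrt{\Delta/D})$. For dense Hamiltonians on $n$ sites it is $O(k^{3/2}\sqrt{d\log d/n})$, which is polynomial in the locality. The proof resembles the seed-and-extender method behind the subsampling theorem of Bernasconi, Castiglioni, Celli, Farina, and Malavolta. As an application, $\Theta(\varepsilon^{-2})$ sampled sites are necessary and sufficient to estimate the ground-state energy of a dense Hamiltonian. This closes the gap between $\varepsilon^{-2}$ and $\varepsilon^{-3}$ left by Bei and Wu (2026).

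## 1 Introduction

Local Hamiltonians are the quantum counterpart of constraint satisfaction problems (CSPs). A $k$-local Hamiltonian $H$ is a sum of $m$ terms, each acting on at most $k$ of $n$ sites of dimension $d$. The goal is to find its smallest eigenvalue. The mean-field approximation minimizes the energy over product states only, and we write $\operatorname{gap}(H)$ for the energy that this loses. In this introduction all terms have norm at most $1$.

Quantum de Finetti theorems bound the gap for permutation-invariant systems [CKMR07]. Gharibian and Kempe [GK12] studied product states for dense instances without symmetry. Brandão and Harrow [BH13] then showed that high degree is enough: on a $D$-regular graph, every 2-local Hamiltonian satisfies
$$\operatorname{gap}(H)/m=O\big((d^2\log d/D)^{1/3}\big).$$
Bergamaschi [Ber23] extended this to irregular instances and any fixed locality, proving $\operatorname{gap}(H)/m=O_{k,d}((n^{k-1}/m)^{1/3})$.

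To our knowledge, the exponent $1/3$ has not been improved, and its optimality has remained open. It is the bottleneck in the recent work of Bei and Wu [BW26]. For $k\ge3$ the known bounds have two further limitations: they require $m\gg n^{k-1}$, and their constants are exponential in $k$.

Our main result determines the exponent and addresses both limitations.

**Theorem (Informal version of Corollary 3.4 and Theorems 6.1 and 6.2).**

1. *If the average site lies in $D$ terms and no two sites share more than $\Delta$ terms, then $\operatorname{gap}(H)/m=O_{k,d}(\sqrt{\Delta/D})$.*
2. *If every $k$-set carries a term and $n\ge2k$, then $\operatorname{gap}(H)/m=O(k^{3/2}\sqrt{d\log d/n})$.*
3. *If every term acts on two sites, then $\operatorname{gap}(H)/m\le\sqrt{(d-1)/D}$. Equality holds for an instance with $D=d-1$.*

*For all $k,d\ge2$, the exponent $1/2$ is optimal.*

### 1.1 Sampling Ground-State Energies

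How many sites must be inspected to estimate the ground-state energy within $\pm\varepsilon n^k$? For fixed $k$ and $d$, Bergamaschi [Ber23] showed that $O(\varepsilon^{-6}\log(1/\varepsilon))$ suffice. Bei and Wu [BW26] improved this to $O(\varepsilon^{-3})$ and proved a lower bound of $\Omega(\varepsilon^{-2})$. We show that their lower bound is tight. We also allow the locality to grow.

**Theorem (Informal version of Theorems 7.1 and 7.2).** *For fixed $k$ and $d$, a sample of $O(\varepsilon^{-2})$ sites suffices. For arbitrary $k$ and $d$, a sample of $\operatorname{poly}(k,d,1/\varepsilon)$ sites suffices.*

### 1.2 Quantum PCPs

A product state is a classical witness of low energy. Hence the theorem of [BH13] rules out high-degree 2-local Hamiltonians as hard instances for the quantum PCP conjecture, unless $\mathsf{NP}=\mathsf{QMA}$. Item 1 above extends this obstruction to every fixed $k$ and $d$ whenever $\Delta/D\to0$, even on sparse hypergraphs.

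Degree alone cannot suffice for $k\ge3$. One can repeat every term of a 2-local Hamiltonian many times, attaching a different idle site from a common pool to each copy. This raises the degree and leaves $\operatorname{gap}(H)/m$ unchanged.

### 1.3 Technical Overview

Our construction has a classical analogue in the structure lemma of Bernasconi et al. [BCCFM26], which builds on [GGR98, BHHS11]. There, the labels on a random *seed* set are fed to an *extender*, which produces a full assignment. Each variable reads a seed lying outside its own block. Thus all variables, including the seed variables, receive their labels from the extender.

Brandão and Harrow also use seeds. They measure a $t$-fraction of the sites, which leaves correlations of order $(tD)^{-1/2}$ among the others. The measured sites are destroyed, at a cost of order $t$. Balancing these two errors gives $D^{-1/3}$.

**An Extender That Keeps the Seeds.** We give every site, measured or not, its state conditioned on the outcomes at the seeds *other than itself*. No site is discarded, so $t$ can be a constant. The proof then has two steps.

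1. **Information lemma:** for a typical $t$, one more seed reveals little about any fixed set of sites.
2. **Structure lemma:** this information controls the error of the extender on each term. The error has two sources: the remaining correlation, and the seeds that fall inside the term.

**Polynomial Dependence on the Locality.** As in [BCCFM26], errors should add over the $k$ positions of a term instead of compounding. Reconstructing a whole term from measurements costs $d^{O(k)}$. For dense instances we measure one site at a time and keep the other $k-1$ sites quantum. A second-moment estimate shows that each such step costs only $O(\sqrt d)$.

Several ingredients are known. Conditioning to reduce correlations appears in [Mon08, BRS11, RT12, BH13]. The information lemma is a form of the area argument from coding theory [MMU08]. The estimator in Section 5 and its moment calculation follow classical shadows [HKP20]. The exact constant in item 3 comes from a separate argument, which adapts the maximum-overlap rounding of Jeronimo, Wu, and Xu [JWX26].

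## 2 Local Hamiltonians

Throughout, $k,d\ge2$ and logarithms are natural. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_1$ for the trace norm, and $\rho_e$ for the marginal of a state $\rho$ on the sites in $e$. We identify a site $i$ with the set $\{i\}$.

**Definition 2.1.** A *$k$-local Hamiltonian* is a sum $H=\sum_{e\in\mathcal E}H_e$. Here $\mathcal E$ is a family of nonempty subsets of $[n]$ of size at most $k$, and $H_e$ is a Hermitian operator on the sites in $e$. Let $\lambda(H)$ be the smallest eigenvalue of $H$, and let $\lambda_{\rm prod}(H)$ be the minimum of $\operatorname{tr}(H\phi)$ over product states $\phi$. Then
$$\operatorname{gap}(H)=\lambda_{\rm prod}(H)-\lambda(H).$$

Let $w_e=\|H_e\|$, and define
$$W_{ij}=\sum_{e\supseteq\{i,j\}}w_e,\qquad W_i=(W_{ij})_{j\ne i},\qquad \partial\mathcal E=\{e\setminus l: e\in\mathcal E,\ |e|\ge2,\ l\in e\}.$$

A state is *separable* if it is a mixture of product states. If $\rho$ is a ground state and $\sigma$ is separable, then
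$$\operatorname{gap}(H)\le\operatorname{tr}H(\sigma-\rho)\le\sum_e w_e\|\rho_e-\sigma_e\|_1.\tag{1}$$

#### Measuring Sites

Fix finitely many unit vectors $v_x\in\mathbb C^d$ and probabilities $p_x$ such that $\sum_xp_x(|v_x\rangle\langle v_x|)^{\otimes3}$ equals the corresponding Haar average. They exist by Carathéodory's theorem. The operators $M_x=dp_x|v_x\rangle\langle v_x|$ form a measurement.

The Haar second-moment formula gives two equivalent identities, valid for every operator $\xi$ on $\mathbb C^d$:
$$(d+1)\sum_x\langle v_x|\xi|v_x\rangle M_x=\xi+\operatorname{tr}(\xi)\,\mathrm{Id},\qquad \xi=\sum_x\operatorname{tr}(M_x\xi)\,\Gamma_x.\tag{2}$$
Here $\Gamma_x=(d+1)|v_x\rangle\langle v_x|-\mathrm{Id}$, so $\|\Gamma_x\|_1=2d-1$.

Fix a state $\rho$, and let $X=(X_1,\dots,X_n)$ be the outcomes of measuring all its sites. For disjoint $R,Z\subseteq[n]$, define
$$\rho_{R|Z}=\frac{\operatorname{tr}_{[n]\setminus R}\big[\rho\bigotimes_{j\in Z}M_{X_j}\big]}{\operatorname{tr}\big[\rho\bigotimes_{j\in Z}M_{X_j}\big]}.$$
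This is the state that $R$ would have if only $Z$ had been measured, with outcome $X_Z$. It is a random density matrix that depends only on $X_Z$, and its mean is $\rho_R$.

Let $h$ be the von Neumann entropy and $\mathrm{KL}$ the relative entropy. For disjoint $R,T,Z$, put
$$I(R;T\mid Z)=\mathbb E\,h(\rho_{R|Z})-\mathbb E\,h(\rho_{R|Z\cup T})=\mathbb E\,\mathrm{KL}(\rho_{R|Z\cup T}\,\|\,\rho_{R|Z}).$$
This is the mutual information between the quantum system $R$ and the outcomes $X_T$, given $X_Z$. We use three standard facts.

- **Chain rule.** $I(R;T\cup T'\mid Z)=I(R;T\mid Z)+I(R;T'\mid Z\cup T)$, and all terms are nonnegative.
- **Data processing.** If $R'$ and $T$ are disjoint subsets of $R$, then $I(R';l\mid Z\cup T)\le I(R;l\mid Z)$.
- **Pinsker's inequality.** $\|\tau-\tau'\|_1^2\le2\,\mathrm{KL}(\tau\|\tau')$.

## 3 Product-State Approximation Theorem

This section states the two lemmas and derives the main theorem from them.

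A *seed set of rate $t$* is a random set $S$ that contains each site independently with probability $t$. It is independent of $X$. For $j\notin R$, define
$$\iota_t(R,j)=\mathbb E_S\,I\big(R;j\mid S\setminus(R\cup j)\big).$$

**Lemma 3.1 (Information Lemma).** *For every $R\subseteq[n]$,*
$$\int_0^1\sum_{j\notin R}\iota_t(R,j)\,dt\le|R|\log d.$$

For a fixed set $S$, the *extender* maps the outcomes $X_S$ to the product state $\bigotimes_i\phi_i$, where
$$\phi_i=\rho_{i|S\setminus i}.$$
Let $\sigma^S=\mathbb E_X\bigotimes_i\phi_i$. This state is separable. It has the same one-site marginals as $\rho$, so terms with $|e|=1$ incur no error.

**Lemma 3.2 (Structure Lemma).** *Fix $S$ and a set $e$ with $2\le|e|\le k$. Let $Z=S\setminus e$, and for $i\in e$ put*
$$K_i=I(i;e\setminus i\mid Z),\qquad J_i=I(e\setminus i;i\mid Z).$$
*Then*
$$\text{(a)}\quad\|\rho_e-\sigma^S_e\|_1\le3(2d)^{k-1}\sum_{i\in e}\sqrt{K_i},\qquad\quad\text{(b)}\quad\|\rho_e-\sigma^S_e\|_1\le8\Big(dk\sum_{i\in e}J_i\Big)^{1/2}.$$

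In $K_i$, site $i$ stays quantum and the rest of $e$ is measured. In $J_i$ the roles are reversed.

**Theorem 3.3 (Product-State Approximation).** *For every state $\rho$ there are separable states $\sigma$ and $\sigma'$, depending only on $\rho$, such that every $k$-local Hamiltonian satisfies*
$$\text{(a)}\quad\sum_ew_e\|\rho_e-\sigma_e\|_1\le(4d)^k\sum_i\|W_i\|_2,$$
$$\text{(b)}\quad\sum_ew_e\|\rho_e-\sigma'_e\|_1\le8k\Big(d\log d\cdot|\partial\mathcal E|\cdot\sum_ew_e^2\Big)^{1/2}.$$
*By (1), both right-hand sides are upper bounds on $\operatorname{gap}(H)$.*

*Proof.* (a) Choose $t$ uniformly in $[1/3,2/3]$, choose $S$ of rate $t$, and let $\sigma=\mathbb E_{t,S}\,\sigma^S$. Write $\iota(i,l)=\mathbb E_t\,\iota_t(i,l)$. By Lemma 3.1,
$$\sum_{l\ne i}\iota(i,l)\le3\log d.\tag{3}$$

Fix $e$ and $i\in e$. For $l\in e\setminus i$, let $T_l=\{j\in e\setminus i:j<l\}$. The chain rule gives
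$$K_i=\sum_{l\in e\setminus i}I\big(i;l\mid(S\setminus e)\cup T_l\big).\tag{4}$$
Given $t$, the event $S\cap(e\setminus\{i,l\})=T_l$ is independent of $S\setminus e$ and has probability at least $3^{-(k-2)}$. On this event, $S\setminus\{i,l\}=(S\setminus e)\cup T_l$. Since information is nonnegative,
$$\mathbb E_S\,I\big(i;l\mid(S\setminus e)\cup T_l\big)\le3^{k-2}\iota_t(i,l).$$

Now apply convexity of the norm, Lemma 3.2(a), and Jensen's inequality:
$$\|\rho_e-\sigma_e\|_1\le3(2d)^{k-1}3^{(k-2)/2}\sum_{i\in e}\sum_{l\in e\setminus i}\sqrt{\iota(i,l)}.$$
Multiply by $w_e$ and sum over $e$. The ordered pair $(i,l)$ receives total weight $W_{il}$. By Cauchy–Schwarz and (3),
$$\sum_{l\ne i}W_{il}\sqrt{\iota(i,l)}\le\|W_i\|_2\sqrt{3\log d}.$$
The resulting constant is $3(2\sqrt3\,d)^{k-1}\sqrt{\log d}\le(4d)^k$.

(b) Choose $t$ uniformly in $[0,1]$, and let $\sigma'=\mathbb E_{t,S}\,\sigma^S$. Write $\iota'=\int_0^1\iota_t\,dt$. By definition, $\mathbb E_{t,S}J_i=\iota'(e\setminus i,i)$. Lemma 3.2(b), Jensen's inequality, and Cauchy–Schwarz give
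$$\sum_ew_e\|\rho_e-\sigma'_e\|_1\le8\sqrt{dk}\,\Big(\sum_ew_e^2\Big)^{1/2}\Big(\sum_{e:|e|\ge2}\ \sum_{i\in e}\iota'(e\setminus i,i)\Big)^{1/2}.$$
The pair $(e\setminus i,i)$ determines $e$. By Lemma 3.1, the last double sum is therefore at most
$$\sum_{R\in\partial\mathcal E}\sum_{j\notin R}\iota'(R,j)\le|\partial\mathcal E|\,k\log d.\qquad∎$$

**Corollary 3.4.** *Let $H$ have $m$ terms of norm at most $1$.*

*(i) If the average site lies in $D$ terms and no two sites share more than $\Delta$ terms, then*
$$\operatorname{gap}(H)\le(4d)^kk^{3/2}\sqrt{\Delta/D}\cdot m.$$

*(ii) If every term acts on exactly $k$ sites, then*
$$\operatorname{gap}(H)\le8k\sqrt{d\log d\cdot\tbinom n{k-1}\,m}\ \le\ 8k^{3/2}\sqrt{\frac{d\log d}{n-k+1}}\,\binom nk.$$

*Proof.* For (i), we have $\|W_i\|_2^2\le\Delta k\deg(i)$ and $\sum_i\sqrt{\deg(i)}\le n\sqrt D\le km/\sqrt D$. For (ii), use $|\partial\mathcal E|\le\binom n{k-1}=\frac k{n-k+1}\binom nk$ and $m\le\binom nk$. ∎

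## 4 Proof of Lemma 3.1 (Information Lemma)

For $Z\subseteq[n]\setminus R$, let $g(Z)=\mathbb E\,h(\rho_{R|Z})$. Then $0\le g(Z)\le|R|\log d$.

Put each $j\notin R$ in $Z$ independently with probability $t_j$. The mean of $g(Z)$ is a multilinear polynomial in the $t_j$. Its derivative in $t_j$ is
$$\mathbb E_Z\big[g(Z\cup j)-g(Z\setminus j)\big]=-\mathbb E_Z\,I(R;j\mid Z\setminus j).$$
Let $f(t)$ be the value of this polynomial when all $t_j$ equal $t$. Then $f'(t)=-\sum_{j\notin R}\iota_t(R,j)$. The integral in the lemma equals $f(0)-f(1)\le|R|\log d$. ∎

## 5 Proof of Lemma 3.2 (Structure Lemma)

We first bound the correlation between one site and a group of sites, in two ways. We then account for the seeds that lie inside $e$.

### 5.1 Decoupling One Site

Let $\tau$ be a state on one site $A$ and a set $B$ of $b$ sites. In this subsection, conditional states and information refer to $\tau$.

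**Lemma 5.1.** $\|\tau-\tau_A\otimes\tau_B\|_1\le(2d)^b\sqrt{2I(A;B)}$, *where the sites of $B$ are measured.*

*Proof.* Let $\Gamma=\bigotimes_{j\in B}\Gamma_{X_j}$. Applying (2) on each site of $B$ gives $\tau=\mathbb E[\tau_{A|B}\otimes\Gamma]$ and $\tau_B=\mathbb E\,\Gamma$. Hence
$$\tau-\tau_A\otimes\tau_B=\mathbb E\big[(\tau_{A|B}-\tau_A)\otimes\Gamma\big].$$
Since $\|\Gamma\|_1\le(2d)^b$, the claim follows from Pinsker's and Jensen's inequalities. ∎

Measuring the single site instead removes the dependence on $b$.

**Lemma 5.2.** $\|\tau-\tau_A\otimes\tau_B\|_1\le7\sqrt{d\,I(B;A)}$, *where the site $A$ is measured.*

*Proof.* Let $\xi=\tau-\tau_A\otimes\tau_B$. Choose a Hermitian $O$ with $\|O\|\le1$ and $\operatorname{tr}(O\xi)=\|\xi\|_1$, and put
$$G=O-\tfrac1d\,\mathrm{Id}\otimes\operatorname{tr}_AO.$$
Then $\operatorname{tr}_AG=0$ and $\|G\|\le2$. Since $\operatorname{tr}_A\xi=0$, we still have $\operatorname{tr}(G\xi)=\|\xi\|_1$.

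Define the operators $G_x=(d+1)\langle v_x|G|v_x\rangle$ on $B$. By (2) and Claim A.1,
$$\sum_xM_x\otimes G_x=G,\qquad\Big\|\sum_xM_x\otimes G_x^2\Big\|\le4(2d+1)\le10d.$$

Consider the following experiment. Measure $A$ to obtain $x$, measure the observable $G_x$ on $B$, and output the resulting eigenvalue $y$. On any state $\omega$, the output has mean $\operatorname{tr}(G\omega)$ and second moment at most $10d$.

Let $P$ and $Q$ be the laws of $y$ on $\tau$ and on $\tau_A\otimes\tau_B$. Monotonicity of relative entropy gives $\mathrm{KL}(P\|Q)\le I(B;A)$. We also have the standard bound $\sum_y(\sqrt{P_y}-\sqrt{Q_y})^2\le\mathrm{KL}(P\|Q)$. By Cauchy–Schwarz,
$$\|\xi\|_1=\sum_yy\,(P_y-Q_y)\le\Big(2\sum_yy^2(P_y+Q_y)\Big)^{1/2}\Big(\sum_y\big(\sqrt{P_y}-\sqrt{Q_y}\big)^2\Big)^{1/2}\le\sqrt{40d\,I(B;A)}.\qquad∎$$

### 5.2 Seeds Inside a Term

Return to the setting of Lemma 3.2, and let $\pi_i=\rho_{i|Z}$ for $i\in e$. The states $\phi_i$ and $\pi_i$ differ only through the seeds in $e\setminus i$.

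**Lemma 5.3.** *We have*
$$\mathbb E\Big\|\bigotimes_{i\in e}\phi_i-\bigotimes_{i\in e}\pi_i\Big\|_1\le\Big(2\sum_{i\in e}K_i\Big)^{1/2}\le\Big(2k\sum_{l\in e}J_l\Big)^{1/2}.$$

*Proof.* By the definition of $I$ and the chain rule,
$$\mathbb E\,\mathrm{KL}(\phi_i\|\pi_i)=I\big(i;(S\cap e)\setminus i\mid Z\big)\le K_i.$$
Relative entropy is additive on tensor products, so Pinsker's and Jensen's inequalities give the first bound.

For the second, expand $K_i$ as in (4). Data processing gives $I(i;l\mid Z\cup T_l)\le I(e\setminus l;l\mid Z)=J_l$. Hence $K_i\le\sum_{l\in e}J_l$ for every $i\in e$. ∎

### 5.3 Conclusion of the Proof of Lemma 3.2

Since $\rho_e=\mathbb E\,\rho_{e|Z}$ and $\sigma_e^S=\mathbb E\bigotimes_{i\in e}\phi_i$, we have
$$\|\rho_e-\sigma^S_e\|_1\le\mathbb E\Big\|\rho_{e|Z}-\bigotimes_{i\in e}\pi_i\Big\|_1+\mathbb E\Big\|\bigotimes_{i\in e}\pi_i-\bigotimes_{i\in e}\phi_i\Big\|_1.\tag{5}$$

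To bound the first term, split off the sites of $e$ one at a time. When $i$ is split from the set $R$ of sites that follow it, the error is $\|\rho_{i\cup R|Z}-\pi_i\otimes\rho_{R|Z}\|_1$. Partial traces do not increase the trace norm. So the first term of (5) is at most $\sum_{i\in e}c_i$, where
$$c_i=\mathbb E\,\big\|\rho_{e|Z}-\pi_i\otimes\rho_{e\setminus i|Z}\big\|_1.$$

Apply Lemmas 5.1 and 5.2 to $\tau=\rho_{e|Z}$, with $A=i$ and $B=e\setminus i$. Averaging over $X_Z$ with Jensen's inequality gives
$$c_i\le(2d)^{k-1}\sqrt{2K_i},\qquad c_i\le7\sqrt{dJ_i}.$$

Together with Lemma 5.3, the first estimate bounds (5) by $\sqrt2\,((2d)^{k-1}+1)\sum_i\sqrt{K_i}$. This proves (a). The second estimate bounds (5) by $(7\sqrt d+\sqrt2)(k\sum_iJ_i)^{1/2}$. This proves (b), since $d\ge2$. ∎

## 6 Tightness

### 6.1 The Exponent

We construct an instance on which a product state is the mean-field optimum but a short entangling evolution lowers the energy. Trial states of this kind also appear in [AGMS21].

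**Theorem 6.1.** *Let $D\ge2$ be a power of two. For every $d\ge2$ there is a Hamiltonian on $K_{D,D}$, with $m=D^2$ terms of norm at most $1$, such that $\operatorname{gap}(H)\ge m/(16\sqrt D)$.*

*For every $2\le k\le n=2D$, there is also a Hamiltonian with a term of norm at most $1$ on each $k$-set and with gap at least $\binom nk/(32\sqrt D)$.*

*Proof.* Let $\mathsf X,\mathsf Y,\mathsf Z$ be the Pauli matrices, extended by zero if $d>2$. Let $(s_{ij})$ be a $D\times D$ Hadamard matrix, where $i$ ranges over the left side and $j$ over the right side. Define
$$H'=\sum_{i,j}\Big(s_{ij}\mathsf X_i\mathsf X_j-\frac{\mathsf Z_i+\mathsf Z_j}{\sqrt D}\Big)=\sum_{i,j}s_{ij}\mathsf X_i\mathsf X_j-\sqrt D\sum_v\mathsf Z_v.$$

*Product states.* Let $x_v$ and $z_v$ be the expectations of $\mathsf X_v$ and $\mathsf Z_v$. Since $x_v^2+z_v^2\le1$, we have $z_v\le1-x_v^2/2$. Since $\|s\|=\sqrt D$, the energy is at least
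$$-\tfrac{\sqrt D}2\|x\|_2^2-\sqrt D\sum_v\big(1-x_v^2/2\big)=-2D^{3/2}.$$

*An entangled state.* Work in the qubit subspace, and apply $V=\exp(-\frac{\mathrm i\theta}2\sum_{i,j}s_{ij}\mathsf X_i\mathsf Y_j)$ to $|0\cdots0\rangle$. The operators $\mathsf X_i\mathsf Y_j$ commute. Hence, for a Pauli string $\mathsf P$,
$$V^\dagger\mathsf PV=\mathsf P\prod\big(\cos\theta-\mathrm i\sin\theta\,s_{ij}\mathsf X_i\mathsf Y_j\big),$$
where the product is over the pairs for which $\mathsf X_i\mathsf Y_j$ anticommutes with $\mathsf P$. For $\mathsf P=\mathsf Z_v$ and for $\mathsf P=\mathsf X_i\mathsf X_j$ there are $D$ such pairs. In each case only one term of the expansion has nonzero expectation, and we obtain
$$\langle\mathsf Z_v\rangle=\cos^D\theta,\qquad\langle\mathsf X_i\mathsf X_j\rangle=s_{ij}\sin\theta\cos^{D-1}\theta.$$

Take $\theta=-\arcsin(1/(2\sqrt D))$. Then $\cos^D\theta=(1-\frac1{4D})^{D/2}\ge\frac78$. The energy is therefore at most $-\frac78(\frac12+2)D^{3/2}=-\frac{35}{16}D^{3/2}$.

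Thus $\operatorname{gap}(H')\ge\frac3{16}D^{3/2}$. Each term of $H'$ has norm at most $3$, so $H=H'/3$ proves the first statement.

For the second, give each $k$-set the average of the terms of $H$ over its $\binom k2$ pairs, with missing terms counted as zero. The sum is $\binom nk H/\binom n2$, and $\binom n2\le2D^2$. ∎

In the last instance $\Delta/D$, in the notation of Corollary 3.4, equals $(k-1)/(n-1)$. So both parts of that corollary are tight up to factors depending only on $k$ and $d$.

### 6.2 The Exact Constant for Two-Local Hamiltonians

For $k=2$ we can also find the best constant. We round a ground state to the product state of maximum overlap. This rounding was used in [JWX26] for permutation-symmetric states; the proof below does not need symmetry.

**Theorem 6.2.** *Every 2-local Hamiltonian satisfies*
$$\operatorname{gap}(H)\le\frac{\sqrt{d-1}}2\sum_i\|W_i\|_2.$$
*For every $d$, equality is attained by an instance with positive gap.*

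*Proof.* Let $\psi$ be a ground state, and let $u=\bigotimes_iu_i$ be a unit product vector maximizing $|\langle u|\psi\rangle|$. Rescale $\psi$ so that $\langle u|\psi\rangle=1$.

Let $f_{i,1},\dots,f_{i,d-1}$ be an orthonormal basis of $u_i^\perp$. For $z\in\mathbb C^{n(d-1)}$, expand
$$p(z)=\Big\langle\bigotimes_i\Big(u_i+\sum_a\bar z_{ia}f_{ia}\Big)\,\Big|\,\psi\Big\rangle=1+L(z)+\tfrac12z^{\top}Tz+O(\|z\|_2^3).$$
Here $L$ is linear, and $T$ is a complex symmetric matrix with blocks $T_{ij}$ and $T_{ii}=0$.

Maximality gives $|p(z)|^2\le\prod_i(1+\|z_i\|_2^2)$. Comparing first-order terms shows that $L=0$. Comparing second-order terms shows that $\operatorname{Re}z^\top Tz\le\|z\|_2^2$ for all $z$. By Takagi's factorization, $\|T\|\le1$. Each block row consists of $d-1$ rows, so
$$\sum_j\|T_{ij}\|_F^2\le d-1.$$

The vector $Hu$ is the sum of three parts:

- the vector $\langle u|H|u\rangle u$;
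- vectors in which exactly one site is orthogonal to its $u_i$, which are orthogonal to $\psi$ because $L=0$;
- for each pair $i<j$, a vector of norm at most $W_{ij}$ in which exactly the sites $i$ and $j$ are orthogonal to $u_i$ and $u_j$.

Since $\lambda(H)=\langle Hu|\psi\rangle$, we get
$$\langle u|H|u\rangle-\lambda(H)\le\sum_{i<j}W_{ij}\|T_{ij}\|_F\le\frac{\sqrt{d-1}}2\sum_i\|W_i\|_2.$$

For equality, use the antisymmetric example of [CKMR07]. Take $n=d$ sites with a swap operator on every pair. The antisymmetric state has energy $-\binom d2$, and the best product state has energy $0$. Both sides of the inequality equal $\binom d2$. ∎

For $m=nD/2$ two-site terms of norm at most $1$, we have $\sum_i\|W_i\|_2\le n\sqrt D$. This gives $\operatorname{gap}(H)/m\le\sqrt{(d-1)/D}$.

## 7 Applications

In this section every term acts on exactly $k$ sites and has norm at most $1$. For $U\subseteq[n]$, let $H_U=\sum_{e\subseteq U}H_e$.

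### 7.1 Optimal Sampling of Ground-State Energies

We use the following result.

**Theorem ([BW26, Theorem 2]).** *Let each variable $x_i$ range over a nonempty compact subset of a Euclidean unit ball. For each $k$-set $e$, let $A_e$ be a multilinear form in the variables of $e$. Let $\|A\|_F$ be the Euclidean norm of all their coefficients, and let $\operatorname{Val}(U)=\max_x\sum_{e\subseteq U}A_e(x_e)$. If $U$ contains each index independently with probability $p$, then*
$$0\le\mathbb E\operatorname{Val}(U)-p^k\operatorname{Val}([n])\le C_k\,p^{k-1/2}n^{(k-1)/2}\|A\|_F.$$

**Theorem 7.1.** *Let $1\le N\le n$, and let $U$ contain each site independently with probability $p=N/n$. Then*
$$\mathbb E\,\big|p^{-k}\lambda(H_U)-\lambda(H)\big|=O_{k,d}\big(n^k/\sqrt N\big).$$

*Proof.* Constants may depend on $k$ and $d$. Let $x_i$ range over density matrices, which lie in the unit ball of the Frobenius norm. Let $A_e(x_e)=-\operatorname{tr}(H_e\bigotimes_{i\in e}x_i)$. Then $\operatorname{Val}(U)=-\lambda_{\rm prod}(H_U)$ and $\|A\|_F\le(dn)^{k/2}$.

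Fix an optimal $x$ for the whole instance, and let $Y=\sum_{e\subseteq U}A_e(x_e)$. Then $Y\le\operatorname{Val}(U)$ and $\mathbb EY=p^k\operatorname{Val}([n])$. Only intersecting pairs of terms contribute to the variance, so
$$\operatorname{Var}Y=O\Big(\sum_{a=1}^k(np)^{2k-a}\Big)=O(N^{2k-1}).$$
By the theorem of Bei and Wu,
$$\mathbb E\,|\operatorname{Val}(U)-\mathbb EY|\le\mathbb E[\operatorname{Val}(U)-Y]+\sqrt{\operatorname{Var}Y}=O(N^{k-1/2}).$$

Corollary 3.4(ii) gives $\mathbb E\operatorname{gap}(H_U)=O(\mathbb E|U|^{k-1/2})=O(N^{k-1/2})$. It also gives $p^k\operatorname{gap}(H)=O(N^{k-1/2})$. Add the three errors and divide by $p^k$. ∎

By Markov's inequality, $O_{k,d}(\varepsilon^{-2})$ sites give error at most $\varepsilon n^k$ with probability $0.99$. This matches the lower bound of [BW26]. Terms on fewer than $k$ sites can also be allowed, since they add only $O_k(n^k/N)$ to the expected error.

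### 7.2 Sampling with Large Locality

A $k$-CSP over $[q]$ has a payoff $P_w:[q]^k\to[0,1]$ for each ordered $k$-tuple $w$ of distinct variables. Let $\mathrm{OPT}(U)$ be the maximum total payoff of the tuples inside $U$, divided by $|U|^k$.

The subsampling theorem of [BCCFM26] states the following, for an absolute constant $c$. If $N=ck^{12}\varepsilon^{-6}\log^2(qk^2/\varepsilon)$ and $n\ge N^2/\varepsilon$, then a uniformly random $N$-set $U$ satisfies $|\mathbb E\,\mathrm{OPT}(U)-\mathrm{OPT}([n])|=O(\varepsilon)$.

**Theorem 7.2.** *For $\varepsilon\in(0,1)$ there is $N=\tilde O(k^{12}d^2/\varepsilon^6)$ such that, whenever $n\ge N^2/\varepsilon$, a uniformly random $N$-set $U$ satisfies*
$$\Big|\mathbb E\,\lambda(H_U)\big/\tbinom Nk-\lambda(H)\big/\tbinom nk\Big|=O(\varepsilon).$$

*Proof.* Take $q=\lceil(3k/\varepsilon)^{2d}\rceil$ unit vectors that form an $(\varepsilon/k)$-net of the unit sphere of $\mathbb C^d$. Use them as the alphabet, and choose $N$ as in the subsampling theorem.

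If $a$ is the product of the vectors assigned to $w$, let the payoff of $w$ be $(1-\langle a|H_w|a\rangle)/2$. Missing terms count as zero. Rounding a pure product state to the net changes the energy of each term by at most $2\varepsilon$.

For every set $U$ of size $r\ge N$, Corollary 3.4(ii) therefore gives
$$\Big|\mathrm{OPT}(U)-\tfrac12\Big(1-\lambda(H_U)\big/\tbinom rk\Big)\Big|\le\frac{k^2}r+\varepsilon+4k^{3/2}\sqrt{\frac{d\log d}{r-k+1}}=O(\varepsilon).$$
The term $k^2/r$ accounts for the normalization by $r^k$. Apply this bound to the sample and to $[n]$, and use the subsampling theorem. ∎

## 8 Conclusions

We showed that the error of the mean-field approximation decays as the inverse square root of the degree, and that this rate is optimal for every fixed locality and dimension. This also determines the number of sites needed to estimate dense ground-state energies.

Two quantitative questions remain. First, the factor $(4d)^k$ in Theorem 3.3(a) is exponential in $k$. We obtain a polynomial factor only under the stronger density condition of part (b). Second, the bound $\sqrt{(d-1)/D}$ is exact at $D=d-1$ and has the right order in $D$ for fixed $d$. We do not know whether it has the right order in both parameters when $1\ll d\ll D$.

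## Appendix A: Useful Claims

**Claim A.1.** *Let $G$ be a Hermitian operator on $A\otimes B$, where $\dim A=d$ and $\operatorname{tr}_AG=0$. Let $G_x=(d+1)\langle v_x|G|v_x\rangle$. Then*
$$\Big\|\sum_xM_x\otimes G_x^2\Big\|\le(2d+1)\|G\|^2.$$

*Proof.* Write $G=\sum_{r,s}|r\rangle\langle s|\otimes G_{rs}$. The $(a,b)$ block of $\sum_xM_x\otimes G_x^2$ is
$$d(d+1)^2\sum_{r,s,r',s'}\mathbb E\big[v_av_sv_{s'}\bar v_b\bar v_r\bar v_{r'}\big]\,G_{rs}G_{r's'},$$
where $v$ is a Haar-random unit vector.

The expectation equals $1/(d(d+1)(d+2))$ times the number of pairings of $(a,s,s')$ with $(b,r,r')$ that match equal indices. The three pairings that join $s$ to $r$ or $s'$ to $r'$ contribute zero, because $\operatorname{tr}_AG=0$. The other three give
$$\sum_xM_x\otimes G_x^2=\frac{d+1}{d+2}\Big(\mathrm{Id}\otimes\operatorname{tr}_A(G^2)+G^2+F\Big),\qquad F_{ab}=\sum_rG_{rb}G_{ar}.$$

The first two summands have norms at most $d\|G\|^2$ and $\|G\|^2$. For the third, take unit vectors $\xi=(\xi_a)$ and $\eta=(\eta_b)$ in $A\otimes B$. Then
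$$|\langle\xi|F|\eta\rangle|=\Big|\sum_{a,b,r}\langle G_{br}\xi_a,\,G_{ar}\eta_b\rangle\Big|\le\Big(\sum_{a,b,r}\|G_{br}\xi_a\|_2^2\Big)^{1/2}\Big(\sum_{a,b,r}\|G_{ar}\eta_b\|_2^2\Big)^{1/2}.$$
Since $\sum_{b,r}G_{br}^\dagger G_{br}=\operatorname{tr}_A(G^2)$, each of the last two sums is at most $d\|G\|^2$. Hence $\|F\|\le d\|G\|^2$. ∎
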